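# A short proof that Burnside groups have cost one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Donoso-Echenique and Silva proved that free Burnside groups of odd exponent at least 665 have cost 1, as do the periodic quotients of non-elementary torsion-free hyperbolic groups of large odd exponent. We give a short proof by exhibiting one explicit random graph, whose connectivity follows from the Borel–Cantelli lemma. The proof uses no information on centralizers, no property (T), and no theorem about cost other than the standard lower bound 1. In a separate final section we show that every countably infinite group of finite exponent has cost 1, which answers a question of the same authors.

## 1. Introduction

The *cost* of a countable group $G$ is the infimum of $\frac12\mathbb E\deg(e)$ over all random connected graphs with vertex set $G$ whose law is invariant under left translations [KM, Proposition 29.5]. Infinite groups have cost at least 1 [Le, G1].

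Let $H^n$ denote the subgroup of $H$ generated by all $n$-th powers, and let $B(m,n)=F_m/F_m^n$ be the free Burnside group. Feldkamp and Kionke [FK] proved that the first $\ell^2$-Betti number of $B(m,p)$ vanishes for large primes $p$. Donoso-Echenique and Silva strengthened this as follows.

**Theorem 1** ([DS, Theorem 1.2]). *Let $H$ be a non-elementary torsion-free hyperbolic group. Then $H/H^n$ has cost 1 for every sufficiently large odd $n$. Moreover, $B(m,n)$ has cost 1 for every $m\ge2$ and every odd $n\ge665$.*

To my knowledge, theirs is the only previous proof. It has four parts.

1. If $H$ has property (T), it applies the Hutchcroft–Pete theorem that infinite Kazhdan groups have cost 1 [HP].
2. Otherwise, it finds an infinite normal subgroup $N$ of infinite index in $H/H^n$. This uses a Kazhdan hyperbolic quotient of $H$, the survival of a given nontrivial element in $H/H^n$, and the finiteness of centralizers in $H/H^n$.
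3. It shows that $N$ has finite cost. To do so it co-induces a random graph from a subgroup and adds random edges inductively along a tower of subgroups, again using finite centralizers.
4. It applies the finite-cost version of Gaboriau's normal subgroup theorem [G2, Theorem 3.4].

### What is new

We deduce Theorem 1 from the following criterion, which we prove directly from the definition of cost.

**Theorem 2.** *Let $G$ be a countable group of finite exponent. Suppose that there are subgroups $K\le N\trianglelefteq L\le G$ such that $K$ is infinite and finitely generated and $L/N$ is infinite. Then $G$ has cost 1.*

Sections 2 and 3 contain the whole proof of Theorem 1. It is simpler than the proof in [DS] in three ways.

- Choosing a least exponent in Lemma 4 makes the connectivity argument work in every group of finite exponent. The theorems on centralizers are not needed.
- The graph is built on $G$ in one step. There is no tower, no co-induction, no intermediate finite-cost statement and no appeal to the normal subgroup theorem.
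- The subgroups come from two quotients of $H$, one showing that $L/N$ is infinite and the other that $K$ is infinite. This removes the case distinction on property (T), the Hutchcroft–Pete theorem, Kazhdan hyperbolic groups and the survival statement.

The remaining inputs are three classical group-theoretic results, stated in Section 3. All three are also used in [DS].

The idea of using the relations $(ak)^n=e$ to get infinitely many independent chances of a connection is from [DS, Proposition 2.5]. Paying for a normal subgroup on only a few of its cosets is the idea behind Gaboriau's theorem. The use of commuting elements to make cheap connections goes back to [G1].

Since Lemma 4 assumes nothing about centralizers, it also applies to subgroups of ultrapowers. This leads to a negative answer to [DS, Question 1.6], which asks for a group of bounded exponent with cost greater than 1.

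**Theorem 3.** *Every countably infinite group of finite exponent has cost 1.*

This includes all Tarski monsters of prime exponent. Its proof, in Section 4, uses more machinery, including [HP]. It plays no part in our proof of Theorem 1.

## 2. Proof of Theorem 2

Let $G$ be a countable group with $g^n=e$ for all $g\in G$, and fix $0<\varepsilon<1$.

We describe invariant random graphs by letting each vertex $x$ *draw* edges to the vertices $xg$, for $g$ in a random set $D(x)$. The family $(D(x))_{x\in G}$ will always have a translation-invariant law. Loops and repeated edges are discarded. Then
$$\mathbb E\deg(e)\le\sum_{g\in G}\Big(\mathbb P\big(g\in D(e)\big)+\mathbb P\big(g\in D(g^{-1})\big)\Big)=2\,\mathbb E|D(e)|.$$
So if the graph is almost surely connected, $\operatorname{cost}(G)$ is at most the expected number of edges drawn by one vertex.

**Sprinkling.** Choose numbers $q_g>0$ with $\sum_{g\in G}q_g=\varepsilon$. Independently for each pair $(x,g)\in G\times G$, *mark* the pair with probability $q_g$. If $(x,g)$ is marked, $x$ draws a *sprinkled edge* to $xg$.

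For a subgroup $K\le G$, a *$K$-walk* is a finite sequence of vertices in which each step either crosses a sprinkled edge (written $\to$) or stays in a left coset of $K$ (written $\rightsquigarrow$).

**Lemma 4.** *Let $K\le G$ be any infinite subgroup. Almost surely, for all $x,a\in G$, there is a $K$-walk from $xa$ to $x$ that lies in $x\langle c\rangle K$ for some $c\in aK$.*

*Proof.* By countability and invariance, we may fix $a$ and take $x=e$. Let $d\ge1$ be least such that the map $c\mapsto c^d$ is constant on some infinite set $C\subseteq aK$, and call the constant value $h$. Since $c^n=e$ for all $c$, such a $d$ exists, and $2\le d\le n$.

*From $a$ to $h$.* By minimality, the maps $c\mapsto c^j$ with $1\le j<d$ are finite-to-one on $aK$. Thus any finite subset of $G$ meets
$$P_c=\{c,c^2,\dots,c^{d-1}\}$$
for only finitely many $c\in C$. We can therefore choose infinitely many $c\in C$ whose sets $P_c$ are pairwise disjoint. For these $c$, the events "$(y,a)$ is marked for every $y\in P_c$" are independent, and each has probability at least $q_a^{\,n}$. Almost surely one of them occurs. Since $c^{j+1}\in c^jaK$, it gives the $K$-walk
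$$a\rightsquigarrow c\to ca\rightsquigarrow c^2\to\cdots\to c^{d-1}a\rightsquigarrow c^d=h.$$

*From $h$ to $e$.* The element $h$ is a power of each element of $C$, so it commutes with all of them. Fix $c_0\in C$. Then $h$ commutes with every $k$ in the infinite set $c_0^{-1}C\subseteq K$. Almost surely $(k,h)$ is marked for some such $k$. This gives the $K$-walk
$$h\rightsquigarrow hk=kh\to k\rightsquigarrow e.$$
(If $h=e$, this part is not needed.)

Both walks lie in $\langle c\rangle K$. ∎

*Proof of Theorem 2.* Let $S$ be a finite generating set of $K$, and enumerate $L=\{l_1,l_2,\dots\}$. Declare each left coset of $N$ in $G$ *open* with probability $\varepsilon$, independently of the other cosets and of the marks. A vertex is open if its coset is. Each coset $xL$ contains infinitely many cosets of $N$, so almost surely it contains an open one.

Let each vertex $x$ draw

- **(a)** its sprinkled edges;
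- **(b)** if $x$ is open, the edges to $xs$ for $s\in S$;
- **(c)** one edge to the first open vertex in the list $xl_1,xl_2,\dots$

This graph is invariant, and a vertex draws at most $\varepsilon+\varepsilon|S|+1$ edges on average. The following statements hold almost surely.

1. *Each open coset $xN$ is connected.* For $a\in N$, Lemma 4 gives a $K$-walk from $xa$ to $x$ inside $xN$. Every coset of $K$ inside $xN$ is connected by the edges (b).

2. *Each coset $xL$ is connected.* Let $y,yl\in xL$. One of the infinitely many pairs $(yv,l)$ with $v\in N$ is marked, and its edge joins $yN$ to $yNl=ylN$. By statement 1, the open vertices of $xL$ are therefore all connected to each other. The edges (c) attach the other vertices of $xL$ to them.

3. *The whole graph is connected.* By Lemma 4 applied to $L$, any two vertices are joined by an $L$-walk. By statement 2, they are joined by a path.

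Hence $1\le\operatorname{cost}(G)\le1+\varepsilon(1+|S|)$. Let $\varepsilon\to0$. ∎

## 3. Proof of Theorem 1

We use the following results of Adian and Ol'shanskii. In (O1) and (O2), $H$ is any non-elementary torsion-free hyperbolic group.

- **(A)** For odd $n\ge665$, the group $B(2,n)$ is infinite [Ad] and contains a subgroup isomorphic to $B(3,n)$ [Ad, Theorem VI.3.7]; see also [Sh].
- **(O1)** The group $H/H^n$ is infinite for all sufficiently large odd $n$ [O1].
- **(O2)** For every non-cyclic subgroup $M\le H$, there is a homomorphism $\pi$ from $H$ onto a non-elementary torsion-free hyperbolic group $Q$ such that $\pi(M)=Q$ [O2, Theorems 1 and 2]. See also [Mi, Lemma 1.1 and Theorem 1, parts 1, 3 and 7].

In each case it suffices to exhibit subgroups $K\le N\trianglelefteq L$ as in Theorem 2.

**Free Burnside groups.** Let $m\ge2$ and let $n\ge665$ be odd. Since $B(2,n)$ is a retract of $B(m,n)$, (A) gives a subgroup $L=\langle x,y,z\rangle$ of $B(m,n)$ that is free Burnside on $x,y,z$. Let $N$ be the normal closure of $z$ in $L$, and put
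$$K=\langle x^izx^{-i}:0\le i<n\rangle\le N.$$
Then $L/N\cong B(2,n)$ is infinite. The group $K$ is normal of index at most $n$ in $\langle x,z\rangle\cong B(2,n)$, so it is infinite too.

**Periodic quotients of hyperbolic groups.** The group $H$ contains a free group of rank 2, and hence a proper non-cyclic subgroup. Apply (O2) to this subgroup to get $\pi_1\colon H\to Q_1$. A proper subgroup maps onto $Q_1$, so $M=\ker\pi_1$ is nontrivial. It is not cyclic, because an infinite cyclic subgroup of a hyperbolic group has virtually cyclic normalizer.

Apply (O2) again to get $\pi_2\colon H\to Q_2$ with $\pi_2(M)=Q_2$. As $Q_2$ is finitely generated, some finitely generated $M_0\le M$ satisfies $\pi_2(M_0)=Q_2$.

By (O1), both $Q_1/Q_1^n$ and $Q_2/Q_2^n$ are infinite for all sufficiently large odd $n$. Both are quotients of $L=H/H^n$. Let $N$ be the kernel of $L\to Q_1/Q_1^n$, and let $K\le N$ be the image of $M_0$. Then $L/N$ is infinite, and $K$ is infinite because it maps onto $Q_2/Q_2^n$.

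This completes the proof of Theorem 1. ∎

## 4. Complement: all groups of finite exponent

We now prove Theorem 3. The plan is to embed $G$ in a larger group $\Gamma$, build a cheap connected graph on $\Gamma$ using the cosets of $G$, and transfer that graph back to $G$. We use the following known facts.

- Countably infinite groups that are amenable [OW] or have property (T) [HP] have cost 1.
- A countable group without property (T) has an affine isometric action on a real Hilbert space with unbounded orbits [BHV, Chapter 2]. The kernel $\exp(-\|v-w\|^2)$ on a Hilbert space is positive semidefinite [BHV, Appendix C].
- If $Z_1,\dots,Z_k$ are jointly Gaussian standard normal variables with nonnegative correlations, then $\mathbb P(\text{all }Z_j>t)\ge\prod_j\mathbb P(Z_j>t)$ [Sl].

Step 1 is a variant of the Gaussian construction of Connes and Weiss [CW]. Step 2 follows arguments in [IKT, Section 2] and [HP, Section 2]. Step 3 is the usual semicontinuity argument for cost, as in [Ke, Section 10].

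**Reductions.** Let $G$ be countably infinite with $g^n=e$ for all $g\in G$. If $G$ is locally finite, it is amenable and we are done. Otherwise it has an infinite finitely generated subgroup $K$. Place independent copies of a $K$-invariant random connected graph on the left cosets of $K$, and sprinkle. The result is $G$-invariant, and it is connected by Lemma 4. Thus $\operatorname{cost}(G)\le\operatorname{cost}(K)$.

We may therefore assume that $G$ has a finite generating set $S$. We may also assume that it does not have property (T). Fix $0<\varepsilon<1$.

**Step 1: a larger group and a random set of cosets.** Take an affine isometric action of $G$ with unbounded orbits, and put $\ell(g)=\|g\cdot0\|$. This function is symmetric, subadditive and unbounded. It changes by a bounded amount along the edges of the Cayley graph. So for each integer $k\ge1$ there are elements $u_{k,i}\in G$ with $\ell(u_{k,i})/i\to k$ as $i\to\infty$.

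Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. Let $\Gamma$ be the subgroup of the ultrapower $G^{\mathbb N}/\mathcal U$ generated by $G$ and the elements $u_k=(u_{k,i})_i$. It is countable and satisfies the law $\gamma^n=e$. Choose a representing sequence $(\gamma_i)$ for each $\gamma\in\Gamma$, constant when $\gamma\in G$, and set
$$\lambda(\gamma)=\lim_{\mathcal U}\ell(\gamma_i)/i.$$
Then $\lambda$ is finite, symmetric and subadditive. It vanishes on $G$, and $\lambda(u_k)=k$.

Let $Z^i$ be the centered Gaussian field on $G$ with covariance $\exp(-\ell(x^{-1}y)^2/i^2)$. Let $Z$ be the centered Gaussian field on $\Gamma$ with the limiting covariance $\exp(-\lambda(x^{-1}y)^2)$. In each field, call a vertex *open* if its value exceeds $t$, where $t$ is chosen so that this has probability $\varepsilon$.

Also give each vertex an independent uniform label in $[0,1]^2$. Let $\xi^i$ and $\xi$ be the processes on $G$ and $\Gamma$ that record the label of each vertex and whether it is open.

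The law of the open/closed pattern on finitely many vertices depends continuously on the covariance matrix, since each coordinate equals $t$ with probability zero. We have the following three properties.

- **(i)** Almost surely $Z$ is constant on each left coset of $G$. By Slepian's inequality, any given collection of at most $n$ cosets is entirely open with probability at least $\varepsilon^n$.
- **(ii)** The process $\xi$ is ergodic under $\Gamma$. Indeed, $\lambda(x^{-1}u_ky)\to\infty$ as $k\to\infty$ for fixed $x,y$. So for finite $F\subseteq\Gamma$, the sets $F$ and $u_kF$ are eventually disjoint, and the restrictions of $\xi$ to them are asymptotically independent.
- **(iii)** For finite $W\subseteq\Gamma$, the law of $(\xi^i_{w_i})_{w\in W}$ converges along $\mathcal U$ in total variation to the law of $(\xi_w)_{w\in W}$. Here we use that $w\mapsto w_i$ is injective on $W$ for $\mathcal U$-almost all $i$.

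**Step 2: a connected graph on $\Gamma$.** Use the first coordinates of the labels to sprinkle on $\Gamma$ as in Section 2. Let $\omega$ consist of the sprinkled edges and the edges $\{x,xs\}$ with $x$ open and $s\in S$.

Apply Lemma 4 to the subgroup $G\le\Gamma$. Almost surely each $\gamma\in\Gamma$ is joined to $e$ by a $G$-walk that meets at most $n$ cosets of $G$. Conditioning on the labels and using (i), we get
$$\mathbb P(e\text{ and }\gamma\text{ are connected in }\omega)\ge\varepsilon^n\qquad\text{for all }\gamma\in\Gamma.$$

Consider the Hilbert space of measurable real functions $f(\omega,C)$, where $C$ is a component of $\omega$, with $\|f\|^2=\mathbb E\sum_Cf(\omega,C)^2$. The group $\Gamma$ acts on it by linear isometries. For the unit vector $f_0(\omega,C)=\mathbf 1_{e\in C}$, the inequality above says that $\langle\gamma f_0,f_0\rangle\ge\varepsilon^n$ for all $\gamma$. So the unique element $f$ of least norm in the closed convex hull of $\Gamma f_0$ is invariant and nonzero.

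By (ii), the function $f(\omega,\cdot)$ is almost surely nonzero. Being square-summable, it attains its maximal absolute value on a finite nonempty set of components, which we call *special*. Almost surely some special component is infinite. Otherwise a uniformly chosen point of their union would have an invariant distribution on the infinite group $\Gamma$.

Now let each vertex $x$ draw one more edge, as follows. Using a fixed enumeration of $\Gamma$, it lists the vertices $x\gamma$ and orders the special components by their first appearance in this list. It picks one of them uniformly, using the second coordinate of its label, and draws an edge to the first listed vertex of that component.

Every vertex is now attached to a special component. Almost surely every special component is picked by some vertex of an infinite special component. The resulting graph is therefore connected. It is an equivariant measurable function of $\xi$, and a vertex draws at most $r=1+\varepsilon(1+|S|)$ edges on average.

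**Step 3: returning to $G$.** By equivariance, there are events $A_\gamma$ with $\sum_\gamma\mathbb P(\xi\in A_\gamma)\le r$ such that $x$ draws an edge to $x\gamma$ exactly when $(\xi_{xy})_{y\in\Gamma}\in A_\gamma$.

Choose a finite family $\mathcal P$ of paths in $\Gamma$ such that, for each $s\in S$, with probability greater than $1-\varepsilon$ the graph contains a path of $\mathcal P$ from $e$ to $s$. Let $V$ be the set of vertices of these paths, and put $T=V^{-1}V$.

Discard the events $A_\gamma$ with $\gamma\notin T$. Approximate the others by events $A'_\gamma$ that depend only on a finite set $F\subseteq\Gamma$ of coordinates. Do this closely enough that $\sum_{\gamma\in T}\mathbb P(\xi\in A'_\gamma)<r+\varepsilon$ and the path probabilities remain greater than $1-\varepsilon$.

For each $i$, define an invariant random graph on $G$ by the same finite rule: for $\gamma\in T$, the vertex $x\in G$ draws an edge to $x\gamma_i$ when $(\xi^i_{xy_i})_{y\in F}\in A'_\gamma$.

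For $\mathcal U$-almost all $i$, we have $(xy)_i=x_iy_i$ for all $x\in V$ and $y\in F\cup T$. Also $e_i=e$ and $s_i=s$ for $s\in S$. Apply (iii) with $W=VF$. It shows that, for some $i$, a vertex draws fewer than $r+\varepsilon$ edges on average, and each $s\in S$ is connected to $e$ with probability greater than $1-\varepsilon$.

Finally, for $s\in S$, let $x$ draw an edge to $xs$ whenever these two vertices are not connected in that graph. The result is an invariant connected graph on $G$, so
$$\operatorname{cost}(G)\le r+\varepsilon+\varepsilon|S|=1+2\varepsilon(1+|S|).$$
Letting $\varepsilon\to0$ proves Theorem 3. ∎

## References

[Ad] S. I. Adian, *The Burnside Problem and Identities in Groups*, Springer, 1979.

[BHV] B. Bekka, P. de la Harpe and A. Valette, *Kazhdan's Property (T)*, Cambridge University Press, 2008.

[CW] A. Connes and B. Weiss, Property T and asymptotically invariant sequences, *Israel J. Math.* 37 (1980).

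[DS] M. Donoso-Echenique and E. Silva, Free Burnside groups of large odd exponent have cost 1, arXiv:2608.20472 (2026).

[FK] C. Feldkamp and S. Kionke, On upper bounds for the first $\ell^2$-Betti number (2023).

[G1] D. Gaboriau, Coût des relations d'équivalence et des groupes, *Invent. Math.* 139 (2000).

[G2] D. Gaboriau, On orbit equivalence of measure preserving actions, in *Rigidity in Dynamics and Geometry*, Springer, 2002.

[HP] T. Hutchcroft and G. Pete, Kazhdan groups have cost 1, *Invent. Math.* 221 (2020); arXiv:1810.11015.

[IKT] A. Ioana, A. S. Kechris and T. Tsankov, Subequivalence relations and positive-definite functions, *Groups Geom. Dyn.* 3 (2009); arXiv:0806.0430.

[Ke] A. S. Kechris, *Global Aspects of Ergodic Group Actions*, American Mathematical Society, 2010.

[KM] A. S. Kechris and B. D. Miller, *Topics in Orbit Equivalence*, Lecture Notes in Mathematics 1852, Springer, 2004.

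[Le] G. Levitt, On the cost of generating an equivalence relation, *Ergodic Theory Dynam. Systems* 15 (1995).

[Mi] A. Minasyan, On residualizing homomorphisms preserving quasiconvexity, *Comm. Algebra* 33 (2005); arXiv:math/0406126.

[O1] A. Yu. Ol'shanskii, Periodic quotient groups of hyperbolic groups, *Mat. Sb.* 182 (1991).

[O2] A. Yu. Ol'shanskii, On residualing homomorphisms and $G$-subgroups of hyperbolic groups, *Internat. J. Algebra Comput.* 3 (1993).

[OW] D. Ornstein and B. Weiss, Ergodic theory of amenable group actions. I: The Rohlin lemma, *Bull. Amer. Math. Soc.* 2 (1980).

[Sh] V. L. Shirvanyan, Embedding the group $B(\infty,n)$ in the group $B(2,n)$, *Math. USSR-Izv.* 10 (1976), 181–199.

[Sl] D. Slepian, The one-sided barrier problem for Gaussian noise, *Bell System Tech. J.* 41 (1962).
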